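\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{The scale of chaos in temperature in even $p$-spin models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that chaos in temperature sets in at the scale $N^{-1/2}$ in all Ising mixed even $p$-spin models with no $2$-spin term and no external field. In every interval of the low temperature phase, the largest number of temperatures whose Gibbs samples are pairwise nearly orthogonal is of exact order $\sqrt N$. The proof is based on Panchenko's idea that joint clustering of two systems conflicts with their invariance properties. We use this conflict to build a function of a cluster that detects the temperature and has Gaussian concentration.
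\end{abstract}

\section{Introduction}

A spin glass is chaotic in temperature if configurations sampled at two close temperatures, with the same disorder, are nearly orthogonal. The explanation proposed by Fisher and Huse \cite{FH} and Bray and Moore \cite{BM} also predicts how close the temperatures can be. In a mean-field system of $N$ spins, the free energies of the competing states differ by quantities of order one, while their energies and entropies are expected to differ by quantities of order $\sqrt N$. A change of temperature of order $N^{-1/2}$ should then reorder the states, and about $\sqrt N$ different states should dominate in turn as the temperature runs through an interval. Krzakala and Martin \cite{KM} worked out this picture in a model with independent random energies and entropies, and Rizzo and Yoshino \cite{RY,YR} studied the level crossings by physics methods in models with one step of replica symmetry breaking. In this paper we prove that $N^{-1/2}$ and $\sqrt N$ are the correct orders for even $p$-spin models with $p\geq 4$, in the whole low temperature phase.

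Let $\Sigma_N=\{-1,+1\}^N$. The Hamiltonian is
\begin{equation}
H(\sigma)=\sum_{p\geq 4,\ p\ \mathrm{even}}\frac{\gamma_p}{N^{(p-1)/2}}\sum_{i_1,\ldots,i_p=1}^N g_{i_1\ldots i_p}\sigma_{i_1}\cdots\sigma_{i_p},
\label{Ham}
\end{equation}
with independent standard Gaussian coefficients. We assume that $\sum 2^p\gamma_p^2<\infty$ and normalize $\sum\gamma_p^2=1$. No genericity is required, so the pure models are included. The covariance of $H$ is $N\xi(R(\sigma,\rho))$, where
$$
R=R(\sigma,\rho)=\frac1N\sum_{i=1}^N\sigma_i\rho_i,\qquad \xi(t)=\sum_p\gamma_p^2t^p .
$$
Let $G_\beta(\sigma)=e^{\beta H(\sigma)}/Z_\beta$ be the Gibbs measure and $\la\,\cdot\,\ra$ its average. We write $\p_{\beta,\beta'}$ for the joint law of the disorder and of two conditionally independent samples, $\sigma$ from $G_\beta$ and $\rho$ from $G_{\beta'}$, and we abbreviate $\p_\beta=\p_{\beta,\beta}$. Chaos is measured by
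$$
Q_N(\beta,\beta')=\e_{\beta,\beta'}R(\sigma,\rho)^2 .
$$

Let $\mu_\beta$ be the Parisi measure, recalled in Section \ref{SecGap}, and let $\beta_c=\sup\{\beta:\mu_\beta=\delta_0\}$ be the critical inverse temperature. Throughout, $I\subset(\beta_c,\infty)$ is a compact interval of positive length. It is known (see (\ref{deriv}) below) that the overlap at a single temperature does not vanish,
\begin{equation}
\liminf_{N\to\infty}\min_{\beta\in I}Q_N(\beta,\beta)\geq q_I:=\min_{\beta\in I}\int\xi\,d\mu_\beta>0 .
\label{qI}
\end{equation}

\medskip
\noindent
\textbf{Definition.} \emph{(Chaotic set of temperatures)} A subset of $I$ is \emph{$\eta$-chaotic} if $Q_N(\beta,\beta')\leq\eta$ for any two distinct points $\beta,\beta'$ in it. We denote by $M_N(I,\eta)$ the largest size of such a subset.

\medskip
\noindent
Our main result determines the order of this number.

\begin{theorem}\label{Th1}
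For every $\eta\in(0,q_I)$ there exist $c,C>0$ such that, for all large $N$,
$$
c\sqrt N\leq M_N(I,\eta)\leq C\sqrt N .
$$
\end{theorem}

The next result describes the threshold for a single change of temperature. We write $|I_N|$ for Lebesgue measure.

\begin{theorem}\label{Th2}
There exists $c=c(\xi,I)>0$ such that the following holds for every positive sequence $\Delta_N\to0$.
\begin{enumerate}
\item[(i)] If $\sqrt N\Delta_N\to0$ then $\liminf_{N}\min_{\beta\in I}Q_N(\beta,\beta+\Delta_N)\geq q_I$.
\item[(ii)] If $\sqrt N\Delta_N\to\infty$ then, for large $N$, there exist sets $I_N\subseteq I$ with $|I_N|\geq c$ such that
$$
\lim_{N\to\infty}\sup_{\beta\in I_N}Q_N(\beta,\beta+\Delta_N)=0 .
$$
Moreover, $\p_{\beta,\beta+\Delta_N}(|R|\geq1/2)\leq5\exp(-cN\Delta_N^2)$ for all $\beta\in I_N$.
\end{enumerate}
\end{theorem}

We also confirm the predicted mechanism. Let $\mathcal E(\sigma)$ be the average of $H$ under $G_\beta$ conditioned on $\{\rho:R(\sigma,\rho)\geq1/2\}$. This is the energy of the cluster of $\sigma$, and its variance from cluster to cluster is $V_N(\beta)=\e\la(\mathcal E(\sigma)-\la H\ra)^2\ra$.

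\begin{theorem}\label{Th3}
There exist $c,C>0$ such that $cN\leq\int_IV_N(\beta)\,d\beta\leq CN$ for all large $N$.
\end{theorem}

Two limitations should be stated. Theorem \ref{Th2}(ii) gives chaos for a positive proportion of the temperatures in every interval. We expect it for all $\beta>\beta_c$, but we do not prove this. Also, the proofs need a gap in the overlap distribution next to zero. They do not apply to the Sherrington--Kirkpatrick model, which has no such gap by the work of Lopatto \cite{Lop}.

Following the work of Chen and Panchenko \cite{CP1} and Chen \cite{ChenChaos}, chaos in temperature was proved by Panchenko \cite{PChaos} for generic even $p$-spin models. Recently, Aronow and Lopatto \cite{AL} proved it without genericity when the two Parisi measures have common support points accumulating at zero, which covers the Sherrington--Kirkpatrick model. For spherical models, chaos holds in some cases \cite{CP2,BSZ} and fails in others \cite{Subag}. These results concern two fixed temperatures. To our knowledge, the scale of temperature chaos has not been determined before in any mean-field Ising spin glass. One difficulty is that asymptotic Gibbs measures are used to compare two Parisi measures, and these become equal when $\beta-\beta'\to0$. Another is that, at the critical scale, the logarithmic cost of a nonzero cross-overlap is of order one, far below the known precision of the Parisi formula for $\log Z_\beta$.

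Our starting point is the main idea of \cite{PChaos}. Two systems with a large cross-overlap share their clusters. Each system also has an invariance property, which comes from the Ghirlanda--Guerra identities \cite{GG} and depends on its temperature. In \cite{PChaos} these two facts force $\beta\mu_\beta([0,q))$ to be the same for both systems. The remaining case is excluded there by a free energy bound, which uses that the solutions of the two Parisi equations have different exponential tails.

We turn this comparison into a measurement. To each cluster we attach a center, which is the same for all nearby temperatures and is a Lipschitz function of the disorder. A small independent part of the disorder is held back, and we look at the local fields that it creates at the center. An invariance property determines the form of their limiting distribution. The first term in the tail of this distribution involves $\beta\mu_\beta(\{0\})$, and the second term then reveals $\beta$, in parallel with the two cases in \cite{PChaos}. So there is a function $Y$ of the cluster whose mean changes by an amount of order $N$ across $I$. On the other hand, $Y$ fluctuates by at most $O(\sqrt N)$ at each temperature. It follows that at least order $\sqrt N$ different clusters are needed to cross $I$. Only the concentration of $Y$ has to be sharp in this argument. Everything else is needed to leading order, and we need no information on replica symmetry breaking inside the clusters.

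The concentration inequality is given in the next section. Section \ref{SecGap} excludes intermediate values of the overlap, Section \ref{SecCluster} constructs the centers, and Sections \ref{SecInv} and \ref{SecTemp} recover the temperature from them. The theorems are proved in Section \ref{SecLarge}. Constants $c,C>0$ never depend on $N$ and may change from line to line, and $N$ is always assumed to be large.

\section{Concentration for invariant functions}\label{SecConc}

Fix one $p$ with $\gamma_p\neq0$, and a number $0<\eps<|\gamma_p|$ that will be chosen in Section \ref{SecCluster}. We realize the Hamiltonian as
$$
H=H'+\eps H^0,\qquad H^0(\sigma)=N^{-(p-1)/2}\,g^0\cdot\sigma^{\otimes p},
$$
where $g^0$ is a standard Gaussian tensor and $H'$ is an independent Hamiltonian with covariance $N(\xi(R)-\eps^2R^p)$. After collecting equal monomials, $H'(\sigma)=\sum_{A\subseteq\{1,\ldots,N\}}c_{|A|}\,g'_A\prod_{i\in A}\sigma_i$ with independent standard Gaussian $g'_A$. The disorder is now a finite-dimensional standard Gaussian vector $g=(g',g^0)$, and we can write
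$$
H'(\sigma)=g'\cdot\tau'(\sigma),\qquad H(\sigma)=g\cdot\tau(\sigma),\qquad\tau(\sigma)\cdot\tau(\rho)=N\xi(R(\sigma,\rho)).
$$
We use $|\cdot|$ for Euclidean norms.

For $\omega\in\Sigma_N$, the \emph{gauge transformation} multiplies configurations coordinatewise by $\omega$, and multiplies each coordinate of $g$ by the value at $\omega$ of the corresponding monomial. It preserves $\p_\beta$, and so do permutations of the sites. We call a function $Y(g,\sigma)$ \emph{invariant} if it is unchanged by gauge transformations. Lipschitz constants always refer to the variable $g$. The following lemma combines two classical tools, gauge symmetry and concentration for log-concave measures, and we claim no novelty for it.

\begin{lemma}\label{LemConc}
Under $\p_\beta$, conditionally on $\sigma$ or on $(\sigma,\rho)$, every $K$-Lipschitz function $Y$ satisfies
\begin{equation}
\e\exp t(Y-\e Y)\leq\exp(t^2K^2/2)\quad\mbox{for all }t\in\Reals .
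\label{subg}
\end{equation}
If $Y(g,\sigma)$ is also invariant and does not depend on $\beta$, then (\ref{subg}) holds without conditioning, and
\begin{equation}
\Bigl|\frac{d}{d\beta}\e_\beta Y\Bigr|\leq K\sqrt N .
\label{speed}
\end{equation}
\end{lemma}
\noindent
\textbf{Proof.} The two conditional densities of $g$ are proportional to
\begin{equation}
e^{-|g|^2/2+\beta g\cdot\tau(\sigma)-\log Z_\beta(g)}\quad\mbox{and}\quad e^{-|g|^2/2+\beta g\cdot(\tau(\sigma)+\tau(\rho))-2\log Z_\beta(g)} .
\label{dens}
\end{equation}
Since $\log Z_\beta$ is convex in $g$, the Hessians of both exponents are at most minus the identity. The Bakry--\'Emery criterion and Herbst's argument \cite[Chapter 5]{Ledoux} give (\ref{subg}) for every density with this property. In particular, the variance of $Y$ is at most $K^2$.

Gauge transformations act transitively on $\Sigma_N$. Hence the conditional law of an invariant function given $\sigma$ does not depend on $\sigma$, and the conditioning can be removed. Finally, $\frac{d}{d\beta}\e_\beta Y=\e(\la YH\ra-\la Y\ra\la H\ra)$, and $H(\sigma)$ is invariant and $\sqrt N$-Lipschitz. The Cauchy--Schwarz inequality gives (\ref{speed}).
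\qed

Let $F_N(\beta)=N^{-1}\e\log Z_\beta$. The lemma shows that $F_N''\leq1$. The expected relative entropy of $G_\beta$ with respect to $G_{\beta'}$ is therefore
$$
N\bigl(F_N(\beta')-F_N(\beta)-(\beta'-\beta)F_N'(\beta)\bigr)\leq N(\beta'-\beta)^2/2,
$$
and Pinsker's inequality yields
\begin{equation}
|Q_N(\beta,\beta')-Q_N(\beta,\beta)|\leq\e\|G_\beta-G_{\beta'}\|_{\mathrm{TV}}\leq\tfrac12\sqrt N\,|\beta-\beta'| .
\label{stable}
\end{equation}
Together with (\ref{qI}), this proves Theorem \ref{Th2}(i). It also shows that the points of an $\eta$-chaotic set are at least $(q_I-\eta)/\sqrt N$ apart, which is the upper bound in Theorem \ref{Th1}.

\section{Intermediate values of the overlap}\label{SecGap}

The goal of this section is the following result. Gaps of this kind were found by Talagrand \cite{Tpspin} for large $p$, and the two-replica bound has been used to produce them in \cite{BJ,CGPR}. We need the additional fact that the gap always extends beyond $1/2$.

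\begin{theorem}[Gap]\label{ThGap}
For every $\beta_0>\beta_c$ there exists $u_1\in(1/2,1)$ with the following property. For every $\eta\in(0,1/2]$ there exists $a>0$ such that
$$
\p_{\beta,\beta'}\bigl(\eta\leq|R|\leq u_1\bigr)\leq e^{-15aN}\quad\mbox{for all }\beta,\beta'\in[\beta_0-a/3,\beta_0+a/3].
$$
\end{theorem}

We first list the known facts that we use. For a probability measure $\mu$ on $[0,1]$, write $\mu(t)=\mu([0,t])$ and let $\Phi$ solve
$$
\partial_t\Phi=-\frac{\beta^2\xi''(t)}2\bigl(\partial_x^2\Phi+\mu(t)(\partial_x\Phi)^2\bigr),\qquad\Phi(1,x)=\log2\cosh x .
$$
Let $\theta(t)=t\xi'(t)-\xi(t)$. The Parisi formula \cite{Guerra,TPF} states that
$$
F(\beta):=\lim_{N\to\infty}F_N(\beta)=\min_\mu\Bigl(\Phi(0,0)-\frac{\beta^2}2\int_0^1\mu(t)\theta'(t)\,dt\Bigr).
$$
The minimizer $\mu_\beta$ is unique \cite{AC2}. The function $F$ is differentiable \cite{PDiff}, with
\begin{equation}
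F'(\beta)=\beta\Bigl(1-\int\xi\,d\mu_\beta\Bigr).
\label{deriv}
\end{equation}
By convexity, $F_N'(\beta)=\beta(1-\e_\beta\xi(R))$ converges to $F'(\beta)$ locally uniformly. Since $\xi(R)\leq R^2$, this gives (\ref{qI}).

From now on $\mu=\mu_\beta$. The function $\Phi$ is even in $x$, its derivatives in $x$ are bounded and continuous, $|\partial_x\Phi|\leq1$ and $0\leq\partial_x^2\Phi\leq1$ (see \cite{AC1,AC2}). Consider the diffusion
$$
dX_t=\beta^2\xi''(t)\mu(t)\partial_x\Phi(t,X_t)\,dt+\beta\xi''(t)^{1/2}dB_t,\qquad X_0=0,
$$
and the functions
$$
\Gamma(t)=\e\bigl(\partial_x\Phi(t,X_t)\bigr)^2,\qquad f(q)=\int_0^q\xi''(t)\bigl(\Gamma(t)-t\bigr)\,dt .
$$
By It\^o's formula, $\Gamma'(t)=\beta^2\xi''(t)\e(\partial_x^2\Phi(t,X_t))^2$. The optimality condition for the Parisi measure \cite{Chen2D,JT} says that every point of its support maximizes $f$ on $[0,1]$. Without external field the support contains $0$, by \cite[Theorem 1]{AC1}. Therefore
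\begin{equation}
f\leq0\quad\mbox{and}\quad\mathrm{supp}\,\mu\subseteq\{f=0\}.
\label{opt}
\end{equation}
We write $\alpha=\mu(\{0\})$. We also need two versions of Guerra's bound, both due to Talagrand.

\begin{proposition}\label{PropT}
Suppose that $0<\alpha<1$.
\begin{enumerate}
\item[(a)] We have $\limsup_NN^{-1}\log\e Z_\beta^\alpha\leq\alpha F(\beta)$.
\item[(b)] Let $q\in[0,1]$ be a possible value of the overlap and let $0<n\leq2\alpha$. Then
$$
\frac1N\e\log\sum_{R(\sigma,\rho)=q}e^{\beta H(\sigma)+\beta H(\rho)}\leq2\Psi_q(n),
$$
where, with $z$ a standard Gaussian variable,
$$
\Psi_q(n)=\frac1n\log\e\exp n\Phi\bigl(q,\beta\xi'(q)^{1/2}z\bigr)-\frac{\beta^2}2n\theta(q)-\frac{\beta^2}2\int_q^1\mu(t)\theta'(t)\,dt .
$$
\end{enumerate}
\end{proposition}
Part (a) follows from \cite{TLD}, where $(\alpha N)^{-1}\log\e Z_\beta^\alpha$ is bounded by the Parisi functional at any measure with mass at least $\alpha$ at zero. Part (b) is the bound for coupled systems from \cite{TObn} and \cite[Section 15.7]{SG2}. In the form given in \cite[Proposition 1]{PChaos}, it is the case of equal temperatures, $u=v=q$, and the constant value $n/2$ for the common parameter on $[0,q]$.

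We will show that $f<0$ on $(0,1/2]$ with the help of an elementary Poincar\'e inequality.

\begin{lemma}\label{LemHardy}
Let $z$ have a density $\varrho$ proportional to $\exp(-z^2/2+U(z))$, where $U$ is smooth and even and $|U'|\leq5/6$. Then $\e\varphi(z)^2\leq\frac83\e\varphi'(z)^2$ for every odd smooth $\varphi$ with bounded derivative.
\end{lemma}
\noindent
\textbf{Proof.} For $z>0$, let $k=\sqrt{1+3z}$ and $w(z)=k-1$. Since $w'>0$,
$$
-w''+(z-U')w'-\frac38w\geq-w''+\Bigl(z-\frac56\Bigr)w'-\frac38w=\frac{k^4+3k^3-14k^2+18}{8k^3}.
$$
The numerator has derivative $k(4k-7)(k+4)$, so its minimum over $k>0$ is attained at $k=7/4$, where it equals $149/256>0$. Now use $(\varphi')^2\geq(\varphi^2/w)'w'$ and integrate by parts. The boundary term at zero vanishes because $\varphi(0)=0$, and we get
$$
\int_0^\infty(\varphi')^2\varrho\geq\int_0^\infty\frac{\varphi^2}w\bigl(-w''+(z-U')w'\bigr)\varrho\geq\frac38\int_0^\infty\varphi^2\varrho .
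$$
The negative half-line is symmetric.
\qed

\begin{lemma}\label{LemContact}
There exists $u_1\in(1/2,1)$ such that $f<0$ on $(0,u_1]$. In particular, $\alpha>0$ and $\mu(t)=\alpha$ on $[0,u_1]$.
\end{lemma}
\noindent
\textbf{Proof.} Since $\Gamma(t)\leq\beta^2\xi'(t)=O(t^3)$, the function $f$ is negative just to the right of zero. Suppose that it has a zero in $(0,1/2]$, and let $q$ be the first one. By (\ref{opt}), $q$ is an interior maximum of $f$, so
$$
\Gamma(q)=q\quad\mbox{and}\quad\Gamma'(q)\leq1 .
$$
Also, $\mu(t)=\alpha$ for $t<q$. On this interval $e^{\alpha\Phi}$ solves the backward heat equation and $X$ is the corresponding Doob transform. Hence $z=X_q/(\beta\xi'(q)^{1/2})$ has a density as in Lemma \ref{LemHardy}, with $U(z)=\alpha\Phi(q,\beta\xi'(q)^{1/2}z)$.

Let us check the bound on $U'$. Since $\e\max H\leq N\sqrt{2\log2}$, equation (\ref{deriv}) gives $\beta\alpha\leq F'(\beta)\leq\sqrt{2\log2}$. Since all degrees in $\xi$ are at least $4$ and $q\leq1/2$, we have $\xi'(q)\leq1/2$ and $\xi'(q)\leq q\xi''(q)/3$. Thus $|U'|\leq\sqrt{\log2}<5/6$. Applying Lemma \ref{LemHardy} to $\varphi(z)=\partial_x\Phi(q,\beta\xi'(q)^{1/2}z)$, we obtain
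$$
q=\Gamma(q)\leq\frac83\,\frac{\xi'(q)}{\xi''(q)}\,\Gamma'(q)\leq\frac89\,q,
$$
a contradiction. So $f<0$ on $(0,1/2]$, and by continuity on a slightly larger interval. By (\ref{opt}), zero is an isolated point of the support, so it is an atom.
\qed

\noindent
\textbf{Proof of Theorem \ref{ThGap}.} First let $\beta=\beta'=\beta_0$, and take $u_1$ from Lemma \ref{LemContact}. For $q\leq u_1$, solving the Parisi equation on $[0,q]$ shows that $\Psi_q(\alpha)=F(\beta)$. At $n=\alpha$, the derivative of the first term of $\Psi_q$ equals $\alpha^{-2}$ times the relative entropy of the law of $X_q$ with respect to the centered Gaussian law of variance $\beta^2\xi'(q)$. By Girsanov's theorem, this entropy is $\frac12\alpha^2\beta^2\int_0^q\xi''(t)\Gamma(t)\,dt$. Therefore $\Psi_q'(\alpha)=\beta^2f(q)/2<0$.

The derivative $\Psi_q'(n)$ is jointly continuous. So there exist $n\in(\alpha,2\alpha]$ and $c>0$ such that $\Psi_q(n)\leq F(\beta)-c$ for all $q\in[\eta,u_1]$. Proposition \ref{PropT}(b), Gaussian concentration of free energies and the symmetry $\rho\to-\rho$ now give
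$$
\p_{\beta_0}(\eta\leq|R|\leq u_1)\leq e^{-20aN}
$$
for some $0<a\leq\min(\beta_0,1/20)$. The event $\max|H|\leq3N$ has probability at least $1-e^{-2N}$, and on this event
\begin{equation}
e^{-2aN}G_{\beta_0}\leq G_\beta\leq e^{2aN}G_{\beta_0}\quad\mbox{for }|\beta-\beta_0|\leq a/3 .
\label{transfer}
\end{equation}
Hence the probability in the theorem is at most $e^{-16aN}+e^{-2N}\leq e^{-15aN}$.
\qed

\section{Joint clustering}\label{SecCluster}

We begin by fixing the parameters. Let $\|g^0\|$ be the supremum of $g^0\cdot(e^1\otimes\cdots\otimes e^p)$ over unit vectors $e^1,\ldots,e^p$. By the usual net argument, $\e\|g^0\|^2\leq CN$, and there exists $C_0\geq1$, depending only on $p$, such that
$$
\Omega=\bigl\{g:\ \max|H|\leq3N,\ \|g^0\|\leq C_0\sqrt N\bigr\}
$$
has probability at least $1-e^{-N}$. This set is preserved by gauge transformations.

Fix $\beta_0>\beta_c$ and let $q_0=\int\xi\,d\mu_{\beta_0}$. Take $u_1$ from Theorem \ref{ThGap} and let $u$ be the midpoint of $[1/2,u_1]$. Let $a$ be given by that theorem for $\eta=\min(2u-1,\sqrt{q_0}/2)$. Note that $a$ does not depend on how $H$ was split. Choose $\delta,r>0$ and $\eps\in(0,|\gamma_p|)$ with
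\begin{equation}
3\delta\leq a,\qquad2r+\beta_0\eps C_0\leq a,
\label{param}
\end{equation}
and let $J=[\beta_0-\delta,\beta_0+\delta]$. We take $\delta$ so small that $J\subset(\beta_c,\infty)$ and $Q_N(\beta,\beta)\geq q_0/2$ on $J$. Any smaller $\delta$ works as well.

Define the cluster of $\sigma$ and the barrier around it by
$$
B(\sigma)=\{\rho:R(\sigma,\rho)>u\},\qquad A(\sigma)=\{\rho:2u-1\leq R(\sigma,\rho)\leq u_1\}.
$$
These sets do not depend on the disorder. Given $g$, we call $\sigma$ \emph{good} if
$$
g\in\Omega\quad\mbox{and}\quad G_{\beta_0}(A(\sigma))\leq e^{-4aN}G_{\beta_0}(B(\sigma)).
$$
Since $H$ is even, $\sigma$ is good if and only if $-\sigma$ is. We call a function $U$ on $\Sigma_N$ \emph{admissible} if $\max|U-\beta_0H|\leq aN$, and we write $Z_U(D)=\sum_{\rho\in D}e^{U(\rho)}$. On $\Omega$, the function $\beta H$ is admissible for every $\beta\in J$.

\begin{lemma}\label{LemSame}
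Let $U$ be admissible. If $\sigma$ is good then $Z_U(A(\sigma))\leq e^{-2aN}Z_U(B(\sigma))$. If $\rho$ is also good and $R(\sigma,\rho)>u$, then
$$
Z_U\bigl(B(\sigma)\triangle B(\rho)\bigr)\leq3e^{-2aN}Z_U(B(\sigma)).
$$
\end{lemma}
\noindent
\textbf{Proof.} The first claim is immediate from the definitions. The triangle inequality for the Hamming distance gives $R(\sigma,\rho')\geq R(\sigma,\rho)+R(\rho,\rho')-1>2u-1$ for $\rho'\in B(\rho)$. Hence $B(\rho)\setminus B(\sigma)\subseteq A(\sigma)$, and in the same way $B(\sigma)\setminus B(\rho)\subseteq A(\rho)$. The first inclusion shows that $Z_U(B(\rho))\leq2Z_U(B(\sigma))$, and the second claim follows.
\qed

Let $\la\,\cdot\,\ra_\sigma$ be the average in $\rho$ under $G_\beta$ conditioned on $B(\sigma)$. Let $\Pi_\beta$ be the law of $(g,\sigma,\rho)$ when $(g,\sigma)$ is sampled from $\p_\beta$ and $\rho$ is sampled from this conditioned measure.

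\begin{lemma}\label{LemGood}
Uniformly in $\beta\in J$, both $\sigma$ and $\rho$ are good with $\Pi_\beta$-probability at least $1-e^{-cN}$. On this event, exchanging $\sigma$ and $\rho$ changes the density of $\Pi_\beta$ by a factor $1+O(e^{-2aN})$.
\end{lemma}
\noindent
\textbf{Proof.} By the choice of $\eta$ and $\delta$ and by symmetry, $\e_\beta G_\beta(B(\sigma))=\p_\beta(R>u)\geq q_0/9$. So $G_\beta(B(\sigma))$ is bounded below with probability bounded below. Its logarithm is invariant and $2\beta\sqrt N$-Lipschitz. By Lemma \ref{LemConc}, the mean of this logarithm is at least $-C\sqrt N$, and for every $t>0$,
\begin{equation}
\p_\beta\bigl(G_\beta(B(\sigma))\leq e^{-tN}\bigr)\leq e^{-c(t)N}.
\label{heavy}
\end{equation}
With $t=a$ and (\ref{transfer}), this gives $G_{\beta_0}(B(\sigma))\geq e^{-3aN}$ outside an exponentially unlikely event. By Theorem \ref{ThGap} with $\beta'=\beta_0$ and Markov's inequality, $G_{\beta_0}(A(\sigma))\leq e^{-7aN}$ with probability at least $1-e^{-8aN}$. Hence $\p_\beta(\sigma\mbox{ is not good})\leq e^{-c_1N}$ for some $c_1>0$.

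The density of $\Pi_\beta$ with respect to $\p_\beta$ is $1_{\{R>u\}}/G_\beta(B(\sigma))$. Thus (\ref{heavy}) with $t=c_1/2$ shows that $\rho$ is also good outside an exponentially unlikely event. The last claim follows from this formula for the density and Lemma \ref{LemSame}.
\qed

In the TAP approach a cluster is described by its barycenter (see \cite{MPV,CPS}). We cannot control the dependence of the barycenter on the disorder, so we regularize it. Let $\hat\tau(\rho)=(\tau'(\rho),\rho)$, so that $|\hat\tau(\rho)|^2\leq2N$. For a probability measure $\pi$ on $\Sigma_N$, write $\pi(\cdot)$ for its average and set
$$
\FF(\pi)=\beta_0\,\pi(H')-\sum_\rho\pi(\{\rho\})\log\pi(\{\rho\})-\frac r2\,|\pi(\hat\tau)|^2 .
$$
This functional is strictly concave. Let $\pi_\sigma$ be its maximizer among the measures supported on $B(\sigma)$. We define the \emph{center} of the cluster and its direction by
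$$
v(\sigma)=\sum_\rho\pi_\sigma(\{\rho\})\,\rho,\qquad e(\sigma)=\frac{v(\sigma)}{|v(\sigma)|}.
$$
They depend only on $g'$ and $\sigma$, and not on $g^0$ or $\beta$. They transform like $\sigma$ under gauge transformations and permutations, and $e(-\sigma)=-e(\sigma)$. Since $v(\sigma)\in[-1,1]^N$ and $v(\sigma)\cdot\sigma\geq uN$,
\begin{equation}
|v(\sigma)|\geq u\sqrt N,\qquad e(\sigma)\cdot\sigma\geq u\sqrt N .
\label{vlarge}
\end{equation}

\begin{theorem}[Clustering]\label{ThCenter}
The vector $e(\sigma)$ is a $C/\sqrt N$-Lipschitz function of $g'$. If $\sigma$ and $\rho$ are good and $R(\sigma,\rho)>u$, then $|e(\sigma)-e(\rho)|\leq e^{-aN/2}$.
\end{theorem}
\noindent
\textbf{Proof.} The first two terms of $\FF$ are concave. Hence, for all $\pi$ supported on $B(\sigma)$,
\begin{equation}
\FF(\pi_\sigma)-\FF(\pi)\geq\frac r2\,|\pi_\sigma(\hat\tau)-\pi(\hat\tau)|^2 .
\label{strong}
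\end{equation}
Let $\pi_1,\pi_2$ be the maximizers for two disorders $g_1',g_2'$. Adding the two instances of (\ref{strong}) gives
$$
r|\pi_1(\hat\tau)-\pi_2(\hat\tau)|^2\leq\beta_0(g_1'-g_2')\cdot\bigl(\pi_1(\tau')-\pi_2(\tau')\bigr).
$$
So $\pi_\sigma(\hat\tau)$, and in particular $v(\sigma)$, is $\beta_0/r$-Lipschitz. With (\ref{vlarge}), this proves the first claim.

The first order condition shows that $\pi_\sigma$ is proportional to $e^U$ on $B(\sigma)$, where
$$
U=\beta_0H'-r\,\pi_\sigma(\hat\tau)\cdot\hat\tau .
$$
On $\Omega$ we have $\max|H^0|\leq C_0N$, so $U$ is admissible by (\ref{param}). Let $D=B(\sigma)\cap B(\rho)$. By Lemma \ref{LemSame}, $\pi_\sigma(D)\geq1-3e^{-2aN}$. Therefore, conditioning $\pi_\sigma$ on $D$ changes each of the three terms of $\FF$ by at most $CNe^{-2aN}$. If $\pi_D$ maximizes $\FF$ among the measures on $D$, it follows that $\FF(\pi_D)\geq\FF(\pi_\sigma)-CNe^{-2aN}$. By (\ref{strong}), the barycenter of $\pi_D$ is within $C\sqrt Ne^{-aN}$ of $v(\sigma)$. The same is true for $v(\rho)$, and the second claim follows.
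\qed

We now introduce the functions that will measure the temperature. With $e=e(\sigma)$, let
$$
x_i=\sum_{j_2,\ldots,j_p}g^0_{ij_2\ldots j_p}e_{j_2}\cdots e_{j_p}
$$
be the field that $g^0$ creates at the site $i$ of the center. Let $\YY$ be the family consisting of
$$
S=\sqrt N\,g^0\cdot e^{\otimes p}=\sqrt N\sum_{i\leq N}e_ix_i\qquad\mbox{and}\qquad Y_\psi=\sum_{i\leq N}\psi(x_i),
$$
where $\psi$ runs over the even $1$-Lipschitz functions with $|\psi|\leq1$.

\begin{lemma}\label{LemStat}
There exists $L\geq1$ such that every $Y\in\YY$ agrees on $\Omega$ with an invariant $L\sqrt N$-Lipschitz function $\tilde Y$ with $|\tilde Y|\leq C_0N$. If $\sigma$ and $\rho$ are good and $|R(\sigma,\rho)|>u$, then $|\tilde Y(g,\sigma)-\tilde Y(g,\rho)|\leq e^{-cN}$.
\end{lemma}
\noindent
\textbf{Proof.} On $\Omega$ the vector $x=(x_i)$ has norm at most $C_0\sqrt N$. It is $1$-Lipschitz as a function of $g^0$ and $pC_0\sqrt N$-Lipschitz as a function of the unit vector $e$. By Theorem \ref{ThCenter}, every $Y\in\YY$ is then $L\sqrt N$-Lipschitz on $\Omega$, for some $L$ that does not depend on $Y$ or $N$. Each $Y$ is invariant, because gauge transformations change the signs of $x_i$ and $e_i$ together. We define $\tilde Y$ as
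$$
\inf_{h\in\Omega}\bigl(Y(h,\sigma)+L\sqrt N|g-h|\bigr),
$$
truncated at $\pm C_0N$. The last claim follows from Theorem \ref{ThCenter} and $Y(g,-\rho)=Y(g,\rho)$.
\qed

\noindent
Since $|S|\leq\sqrt N\|g^0\|$, we have $\e_\beta|Y-\tilde Y|\to0$ uniformly over $\YY$.

\section{Invariance properties}\label{SecInv}

In this section $\beta\in J$ is fixed, and constants may depend on it. Let
$$
\kappa(\sigma,\rho)=\frac{e(\sigma)\cdot\rho}{\sqrt N}\in[-1,1],\qquad\kappa_N=\e_\beta\kappa(\sigma,\sigma)\in[u,1].
$$
Let $\chi(\sigma,\rho)$ be the sign of $R(\sigma,\rho)$ if $|R(\sigma,\rho)|>u$, and zero otherwise. We first show that $\kappa(\sigma,\rho)$ asymptotically takes only three values, however complicated the overlaps inside a cluster may be.

\begin{lemma}\label{LemKappa}
We have $\kappa(\sigma,\rho)-\kappa_N\chi(\sigma,\rho)\to0$ in probability, under both $\p_\beta$ and $\Pi_\beta$. Moreover, for all small enough $\vartheta>0$,
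\begin{equation}
\e_\beta\exp\bigl(\vartheta N\kappa(\sigma,\rho)^p\bigr)\leq C\exp\bigl(\vartheta N\kappa_N^p+C\vartheta^2N\bigr).
\label{expmom}
\end{equation}
\end{lemma}
\noindent
\textbf{Proof.} The function $\kappa(\sigma,\sigma)$ is invariant and $C/\sqrt N$-Lipschitz, so it satisfies (\ref{subg}) with $K=C/\sqrt N$. If $\chi\neq0$ and both configurations are good, then Theorem \ref{ThCenter} gives
\begin{equation}
|\kappa(\sigma,\rho)-\chi(\sigma,\rho)\kappa(\rho,\rho)|\leq e^{-aN/2}.
\label{inside}
\end{equation}
By Lemma \ref{LemGood}, this proves the convergence under $\Pi_\beta$, and under $\p_\beta$ on the event $\chi\neq0$.

To treat the event $\chi=0$, consider the conditional mean of $\kappa(\sigma,\rho)$ given $(\sigma,\rho)$ under $\p_\beta$. By gauge and permutation symmetry, it is a function $k_N(R)$ of the overlap. This function is odd, because replacing $\rho$ by $-\rho$ does not change the density in (\ref{dens}). Suppose that $R>0$. Let $\tilde\rho$ be obtained from $\rho$ by flipping $NR$ spins at which $\rho$ agrees with $\sigma$. Then
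$$
R(\sigma,\tilde\rho)=-R,\qquad|\kappa(\sigma,\rho)-\kappa(\sigma,\tilde\rho)|\leq2\sqrt R,\qquad|\tau(\rho)-\tau(\tilde\rho)|\leq C\sqrt{NR}.
$$
In (\ref{dens}), move $\tau(\rho)$ to $\tau(\tilde\rho)$ along a segment. All intermediate densities satisfy (\ref{subg}). The derivative of the mean of $\kappa(\sigma,\rho)$ along the segment is its covariance with $\beta g\cdot(\tau(\tilde\rho)-\tau(\rho))$, which is at most $C\sqrt R$ in absolute value. Hence
$$
2|k_N(R)|=|k_N(R)-k_N(-R)|\leq C\sqrt{|R|}.
$$
By Lemma \ref{LemConc}, $\kappa(\sigma,\rho)$ deviates from $k_N(R)$ by a fixed amount with exponentially small probability. For every $\eta'>0$, the event $\eta'\leq|R|\leq u$ is also exponentially unlikely. Indeed, we can use Theorem \ref{ThGap} centered at $\beta$ for $|R|\leq1/2$, and centered at $\beta_0$ for $|R|\geq1/2$. So, for every $t>0$,
\begin{equation}
\p_\beta\bigl(\chi=0,\ |\kappa(\sigma,\rho)|\geq t\bigr)\leq e^{-c(t)N},
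\label{outside}
\end{equation}
which completes the proof of the convergence.

By (\ref{inside}), (\ref{outside}) with $t=1/2$, and $\kappa(\rho,\rho)>1/2$, outside an event of probability $e^{-cN}$ we have
$$
\kappa(\sigma,\rho)^p\leq\kappa_N^p+p|\kappa(\rho,\rho)-\kappa_N|+pe^{-aN/2}.
$$
For $\vartheta\leq c$ the exceptional event contributes at most one to (\ref{expmom}), and the rest is bounded by (\ref{subg}).
\qed

Let $W=2G_\beta(B(\sigma))$ be the weight of the cluster of $\sigma$ together with its reflection, and let $m_1=\la\rho_1\ra_\sigma$ be the magnetization of the first spin in this cluster. By symmetry between sites, $\e_\beta x_1^2\leq\e\|g^0\|^2/N\leq C$. Therefore, every subsequence has a further subsequence along which
\begin{equation}
\kappa_N\to\kappa,\qquad\frac{\e_\beta S}N\to s,\qquad\e_\beta(1-W)\to\zeta,\qquad(x_1,m_1)\to(x,m)\mbox{ in law}.
\label{limits}
\end{equation}
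We fix such a subsequence and set
\begin{equation}
\lambda=\beta\eps\kappa^{p-1}>0 .
\label{lambda}
\end{equation}

\begin{theorem}[Invariance]\label{ThInv}
We have $s=\lambda\kappa\zeta$ and $0<\zeta\leq1$. For every compactly supported $C^1$ function $\varphi$ on $\Reals\times[-1,1]$,
\begin{equation}
\e\Bigl[\partial_x\varphi+\lambda(1-m^2)\partial_m\varphi+(\lambda\zeta m-x)\varphi\Bigr]=0,
\label{Stein}
\end{equation}
where $\varphi$ and its derivatives are evaluated at $(x,m)$.
\end{theorem}
\noindent
\textbf{Proof.} Let $T$ be a tensor that depends only on $(g',\sigma)$, and let $\partial_T$ be the derivative in $g^0$ in the direction $T$. Gaussian integration by parts, for each $\sigma$ separately, gives
\begin{equation}
\e_\beta\bigl[(g^0\cdot T)\Theta\bigr]=\e_\beta\Bigl[\partial_T\Theta+\beta\Theta\bigl(\partial_TH(\sigma)-\la\partial_TH(\rho)\ra\bigr)\Bigr],
\label{ibp}
\end{equation}
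where the Gibbs average is in $\rho$ only. We use this for $C^1$ functions $\Theta$ of $(x_1,m_1)$ that are bounded and have bounded derivatives. Note that $\partial_Tm_1$ equals $\beta$ times the covariance of $\rho_1$ and $\partial_TH(\rho)$ under $\la\,\cdot\,\ra_\sigma$.

\emph{Step 1: the weight of the cluster.} Take $T=e^{\otimes p}/\sqrt N$. Then
$$
g^0\cdot T=S/N,\qquad\partial_TH(\rho)=\eps\kappa(\sigma,\rho)^p,\qquad\partial_Tx_1=e_1/\sqrt N .
$$
By Lemma \ref{LemKappa}, $\partial_Tm_1\to0$ and $\la\kappa(\sigma,\rho)^p\ra-\kappa^pW\to0$ in $L^1$. So (\ref{ibp}) becomes
$$
\e_\beta[\Theta S/N]=\lambda\kappa\,\e_\beta[\Theta(1-W)]+o(1).
$$
The choice $\Theta=1$ gives $s=\lambda\kappa\zeta$. By Lemmas \ref{LemConc} and \ref{LemStat}, $S/N\to s$ in $L^1$. We obtain an identity of Ghirlanda--Guerra type,
\begin{equation}
\e_\beta[\Theta(1-W)]=\zeta\,\e_\beta\Theta+o(1).
\label{GG}
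\end{equation}

\emph{Step 2: the field at one site.} Take $T=(1,0,\ldots,0)\otimes e^{\otimes(p-1)}$ and $\Theta=\varphi(x_1,m_1)$. Now
$$
g^0\cdot T=x_1,\qquad\partial_TH(\rho)=\eps\rho_1\kappa(\sigma,\rho)^{p-1},\qquad\partial_Tx_1=1 .
$$
Since $p-1$ is odd and $\la\rho_1\chi(\sigma,\rho)\ra=Wm_1$, Lemma \ref{LemKappa} turns (\ref{ibp}) into
$$
\e_\beta[x_1\varphi]=\e_\beta\bigl[\partial_x\varphi+\lambda(1-m_1^2)\partial_m\varphi+\lambda(\sigma_1-Wm_1)\varphi\bigr]+o(1).
$$
Write $\e_\beta[\sigma_1\varphi]$ as an expectation under $\Pi_\beta$ and exchange $\sigma$ and $\rho$, using Lemma \ref{LemGood}. For good pairs, the exchange changes $(x_1,m_1)$ by $o(1)$, by Theorem \ref{ThCenter} and Lemma \ref{LemSame}. Hence $\sigma_1$ can be replaced by $\rho_1$, and then by its average $m_1$. The last term becomes $\lambda\e_\beta[(1-W)m_1\varphi]$, and (\ref{GG}) with $\Theta=m_1\varphi$ proves (\ref{Stein}).

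\emph{Step 3: positivity of $\zeta$.} Let $\alpha=\mu_\beta(\{0\})$, which lies in $(0,1)$ by Lemma \ref{LemContact} and $\beta>\beta_c$. Write $\e Z_\beta^\alpha=\sum_\sigma\e\,e^{\beta H(\sigma)}Z_\beta^{\alpha-1}$. In the term $\sigma$, condition on $g'$ and shift $g^0$ by $t\sqrt Ne(\sigma)^{\otimes p}$, where $t>0$ is small. With $\vartheta=\beta\eps t$, the shift adds $\vartheta N\kappa(\sigma,\rho)^p$ to $\beta H(\rho)$. The Cameron--Martin formula gives
$$
\e Z_\beta^\alpha=\e_\beta\biggl[Z_\beta^\alpha\,\frac{\exp\bigl(-tS-t^2N/2+\vartheta N\kappa(\sigma,\sigma)^p\bigr)}{\bigl\la\exp\vartheta N\kappa(\sigma,\rho)^p\bigr\ra^{1-\alpha}}\biggr].
$$
By Jensen's inequality and (\ref{expmom}),
$$
\frac1N\log\e Z_\beta^\alpha\geq\alpha F_N(\beta)-t\,\frac{\e_\beta S}N+\alpha\vartheta\kappa_N^p-Ct^2-\frac CN .
$$
Comparing with Proposition \ref{PropT}(a), we get $ts\geq t\alpha\lambda\kappa-Ct^2$. Letting $t\to0$ gives $\zeta\geq\alpha>0$.
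\qed

We will also need to know that $m$ is rarely close to $\pm1$.

\begin{lemma}\label{LemMom}
We have $\e(1-|m|)^{-k}<\infty$ for every $k\geq1$.
\end{lemma}
\noindent
\textbf{Proof.} Let $\hat\rho$ be $\rho$ with the first spin flipped, and let $d(\rho)=H(\rho)-H(\hat\rho)$. This function is invariant and $2\xi'(1)^{1/2}$-Lipschitz. By integration by parts,
$$
|\e_\beta d(\sigma)|=\beta\bigl|\e_\beta(\tau(\sigma)-\tau(\hat\sigma))\cdot(\tau(\sigma)-\tau(\rho))\bigr|\leq4\beta\xi'(1).
$$
So Lemma \ref{LemConc} gives $\e_\beta e^{k\beta|d(\sigma)|}\leq C_k$.

Let $D$ be the set of good $\rho$ with $R(\sigma,\rho)>u_1$. For $\rho\in D$, both $\rho$ and $\hat\rho$ lie in $B(\sigma)$ and have weight at least $G_\beta(\rho)e^{-\beta|d(\rho)|}$. Their first spins are opposite, and each pair $\{\rho,\hat\rho\}$ arises from at most two points of $D$. Therefore
$$
1-|m_1|\geq\bigl\la1_De^{-\beta|d(\rho)|}\bigr\ra_\sigma .
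$$
Let $E$ be the event that $\sigma$ is good and $\la1_D\ra_\sigma\geq1/2$. Its probability tends to one, by Lemmas \ref{LemSame} and \ref{LemGood}. By Jensen's inequality, followed by the exchange of $\sigma$ and $\rho$ in Lemma \ref{LemGood},
$$
\e_\beta\bigl[1_E(1-|m_1|)^{-k}\bigr]\leq2^{k+1}\e_\beta\bigl[1_E\bigl\la1_De^{k\beta|d(\rho)|}\bigr\ra_\sigma\bigr]\leq2^{k+2}C_k .
$$
Fatou's lemma finishes the proof.
\qed

\section{Recovering the temperature from a cluster}\label{SecTemp}

The magnetization $m$ depends on the temperature, but $x$ and $s$ come from the center alone. We now show that they already determine $\beta$. The Gaussian density tilted by $\cosh^\zeta$ that appears below is familiar from the cavity method \cite{MPV}. Reading the temperature from an exponential tail follows the comparison of two Parisi equations in \cite[Section 7]{PChaos}.

\begin{theorem}\label{ThIdent}
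Suppose that the limits (\ref{limits}) for two inverse temperatures in $J$ have the same value of $s$ and the same law of $x$. Then the two temperatures are equal.
\end{theorem}
\noindent
\textbf{Proof.} Consider one such limit. By Lemma \ref{LemMom}, $|m|<1$ almost surely, so we can define $b$ by $m=\tanh(\lambda x+b)$. In the coordinates $(x,b)$, the vector field $\partial_x+\lambda(1-m^2)\partial_m$ is the derivative in $x$ at fixed $b$. For smooth compactly supported $\varphi_1,\varphi_2$, equation (\ref{Stein}) therefore gives
$$
\e\,\varphi_2(b)\Bigl[\varphi_1'(x)+\bigl(\lambda\zeta\tanh(\lambda x+b)-x\bigr)\varphi_1(x)\Bigr]=0 .
$$
Letting $\varphi_1$ run through a countable dense family, we see that the conditional law of $x$ given $b$ almost surely solves a first order linear differential equation in the sense of distributions. Hence it has a density proportional to
$$
e^{-x^2/2}\cosh^\zeta(\lambda x+b).
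$$
Since $e^{-\lambda|x|}\leq\cosh(\lambda x+b)/\cosh b\leq e^{\lambda|x|}$, all exponential moments of $x$ are finite. By Lemma \ref{LemMom} the same is true for $\lambda x+b$, and hence for $b$. The normalizing constant of the conditional density is at least $\sqrt{2\pi}$. So $x$ has the density $e^{-x^2/2}\Lambda(x)$, where
$$
\Lambda(x)=\int\cosh^\zeta(\lambda x+b)\,d\nu(b)
$$
and $\nu$ is a nonzero finite measure with all exponential moments. The function $\Lambda$ is continuous, so it is determined by the law of $x$.

We have $\cosh^\zeta t=2^{-\zeta}e^{\zeta t}(1+e^{-2t})^\zeta$, and $|(1+w)^\zeta-1-\zeta w|\leq w^2$ for all $w\geq0$. Therefore, as $x\to+\infty$,
$$
\Lambda(x)=a_0e^{\lambda\zeta x}+a_1e^{(\lambda\zeta-2\lambda)x}+O\bigl(e^{(\lambda\zeta-4\lambda)x}\bigr),
$$
where $a_0=2^{-\zeta}\int e^{\zeta b}d\nu(b)$ and $a_1=\zeta2^{-\zeta}\int e^{(\zeta-2)b}d\nu(b)$. Both coefficients are positive, because $\zeta>0$. The first term determines $\lambda\zeta$, and the second then determines $\lambda$. The identity $s=\lambda\kappa\zeta$ determines $\kappa$, and $\beta=\lambda/(\eps\kappa^{p-1})$ by (\ref{lambda}).
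\qed

Let $\beta_-<\beta_+$ be the endpoints of $J$.

\begin{theorem}\label{ThThermo}
There exists $c_*>0$ such that, for every large $N$, some $Y\in\YY$ satisfies
$$
\bigl|\e_{\beta_+}\tilde Y-\e_{\beta_-}\tilde Y\bigr|\geq c_*N .
$$
\end{theorem}
\noindent
\textbf{Proof.} Otherwise, along some subsequence, this difference is $o(N)$ uniformly over $\YY$. Pass to a further subsequence along which (\ref{limits}) holds at both $\beta_-$ and $\beta_+$. The choice $Y=S$ shows that the two values of $s$ agree. Since $\e_\beta Y_\psi=N\e_\beta\psi(x_1)$, the two laws of $|x|$ agree. The law of $x_1$ is symmetric, by the gauge transformation at the first site, so the two laws of $x$ agree. This contradicts Theorem \ref{ThIdent}.
\qed

\section{Large values of the overlap}\label{SecLarge}

Take $\beta_0$ in the interior of $I$, and take $\delta$ so small that $J\subseteq I$. For each $N$, let $Y$ be given by Theorem \ref{ThThermo} and define $y_N(\beta)=\pm\e_\beta\tilde Y/N$. By (\ref{speed}), with the right choice of sign,
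\begin{equation}
y_N\mbox{ is $L$-Lipschitz}\qquad\mbox{and}\qquad y_N(\beta_+)-y_N(\beta_-)\geq c_* .
\label{yN}
\end{equation}
The following bound holds however close the two temperatures are.

\begin{theorem}\label{ThKey}
For all $\beta,\beta'\in J$,
$$
\p_{\beta,\beta'}\bigl(|R|\geq1/2\bigr)\leq4\exp\Bigl(-\frac{N(y_N(\beta)-y_N(\beta'))^2}{18L^2}\Bigr)+e^{-cN}.
$$
\end{theorem}
\noindent
\textbf{Proof.} Let $t=N|y_N(\beta)-y_N(\beta')|$. We can assume that $t\geq3$, since otherwise the right side exceeds one. By Theorem \ref{ThGap} and Lemma \ref{LemGood}, outside an event of probability $e^{-cN}$, both configurations are good and $|R|\notin[1/2,u]$. If in addition $|R|\geq1/2$, then $|\tilde Y(g,\sigma)-\tilde Y(g,\rho)|\leq1\leq t/3$ by Lemma \ref{LemStat}. The means of these two variables differ by $t$, so one of them is at least $t/3$ away from its mean. The marginal laws of $(g,\sigma)$ and $(g,\rho)$ are those of single systems. By Lemma \ref{LemConc}, each of the two deviations has probability at most $2\exp(-t^2/(18L^2N))$.
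\qed

\noindent
\textbf{Proof of Theorem \ref{Th1}.} The upper bound was proved after (\ref{stable}). For the lower bound we can assume that $\eta\leq1/2$. By Theorem \ref{ThGap}, we can take $\delta$ so small that $\p_{\beta,\beta'}(\sqrt{\eta/2}\leq|R|\leq1/2)\to0$ uniformly in $\beta,\beta'\in J$. Choose $K$ with $4\exp(-K^2/(18L^2))\leq\eta/4$. By (\ref{yN}) and the intermediate value theorem, there are at least $c_*\sqrt N/K$ points of $J$ at which the values of $y_N$ are pairwise at least $K/\sqrt N$ apart. For any two of them, Theorem \ref{ThKey} gives $Q_N(\beta,\beta')\leq\eta/2+\eta/4+o(1)\leq\eta$.
\qed

\noindent
\textbf{Proof of Theorem \ref{Th2}.} Part (i) was proved after (\ref{stable}). For part (ii), write $\Delta=\Delta_N$ and let
$$
I_N=\Bigl\{\beta\in[\beta_-,\beta_+-\Delta]:\ y_N(\beta+\Delta)-y_N(\beta)\geq\frac{c_*\Delta}{4|J|}\Bigr\}.
$$
By (\ref{yN}),
$$
\Delta(c_*-L\Delta)\leq\int_{\beta_-}^{\beta_+-\Delta}\bigl(y_N(\beta+\Delta)-y_N(\beta)\bigr)\,d\beta\leq\frac{c_*\Delta}4+L\Delta|I_N| .
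$$
Hence $|I_N|\geq c_*/(4L)$ for large $N$. For $\beta\in I_N$, Theorem \ref{ThKey} gives the stated bound on the probability that $|R|\geq1/2$.

It remains to consider smaller overlaps. Given $\eta\in(0,1/2]$, cover $J$ by the interiors of finitely many of the intervals provided by Theorem \ref{ThGap}. Since $\Delta_N\to0$, for large $N$ every pair $\beta,\beta+\Delta_N\in J$ lies in one of them. So $\p_{\beta,\beta+\Delta_N}(\eta\leq|R|\leq1/2)\to0$ uniformly, and $Q_N(\beta,\beta+\Delta_N)\leq\eta^2+o(1)$ uniformly on $I_N$. Since $\eta$ is arbitrary, this finishes the proof.
\qed

\noindent
\textbf{Proof of Theorem \ref{Th3}.} Let $\beta\in J$. In this proof, exponentially unlikely events contribute $o(1)$, uniformly on $J$, because all moments of $\max|H|$ grow polynomially in $N$. For good $\sigma$, Lemma \ref{LemSame} shows that $\mathcal E(\sigma)-\la H\ra_\sigma$ is exponentially small. By Jensen's inequality, the exchange of $\sigma$ and $\rho$ under $\Pi_\beta$, and Lemma \ref{LemConc},
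$$
V_N(\beta)\leq\e_\beta\bigl(H(\sigma)-\la H\ra\bigr)^2+o(1)\leq N+o(1).
$$
This argument applies in a neighborhood of any $\beta_0>\beta_c$, so the upper bound follows by compactness of $I$.

For the lower bound, the same exchange and Lemma \ref{LemStat} give
$$
\frac d{d\beta}\e_\beta\tilde Y=\e_\beta\bigl[(\tilde Y-\e_\beta\tilde Y)(H(\sigma)-\la H\ra)\bigr]=\e_\beta\bigl[(\tilde Y-\e_\beta\tilde Y)(\mathcal E(\sigma)-\la H\ra)\bigr]+o(1).
$$
By Lemma \ref{LemConc}, the right side is at most $L\sqrt{NV_N(\beta)}+o(1)$ in absolute value. Integrating over $J$ and using Theorem \ref{ThThermo} and the Cauchy--Schwarz inequality, we get
$$
c_*N\leq L\Bigl(N|J|\int_JV_N(\beta)\,d\beta\Bigr)^{1/2}+o(1),
$$
which is the lower bound.
\qed

\end{document}
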